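\documentclass[a4paper,10pt,oneside,reqno]{amsart}
\usepackage[a4paper]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[mathscr]{euscript}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{\mathbb R Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Ind}{Ind}
\newcommand{\cC}{\mathscr C}
\newcommand{\cA}{\mathscr A}
\newcommand{\cP}{\mathcal P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\sD}{\mathsf D}
\newcommand{\lotimes}{\otimes^{\mathbb L}}

\newtheorem{introtheorem}{Theorem}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
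\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Generic flatness of t-structures and moduli of semistable objects}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Bridgeland semistability is an open condition in families. This holds for every stability condition with the support property, on any pretriangulated dg-category over an algebraically closed field. For smooth and proper categories we deduce that the hearts of stability conditions satisfy generic flatness, which solves a problem of Abramovich and Polishchuk for these hearts. For every numerical stability condition, the semistable objects then form an algebraic stack, and semistable reduction holds over bases of any dimension. No boundedness hypothesis is needed. The main tool is a B\'ezout inequality for rank functions.
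\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Context}
The deformation theory of t-structures of Genovese, Lowen and Van den Bergh \cite{GLV}, continued with Symons in \cite{GLSV}, is built on a change of rings: a t-structure on a dg-category induces one on its category of $R$-linear objects. That theory is infinitesimal, and over an Artinian local ring a family of objects is flat for the t-structure as soon as its closed fibre lies in the heart. To pass from deformations to moduli, one has to know what happens on an actual neighbourhood. \emph{If one member of an algebraic family lies in the heart, or is semistable, is the same true of the nearby members?}

This question goes back to Abramovich and Polishchuk, who stated it as the \emph{generic flatness problem} for noetherian hearts \cite[Problem 3.5.1]{AP}. Their aim was to construct moduli spaces for Bridgeland's stability conditions \cite{Br}. They showed that an object in the heart over a smooth base is flat at a dense set of points, but not that this set contains an open one. The difficulty appears over bases of dimension at least two, where the bad points might be Zariski dense while meeting each curve in a finite set. For modules over noetherian algebras this does happen \cite{Ro}.

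Openness of semistability has since been proved for particular stability conditions. Toda \cite{To} treated the distinguished component of the stability space of a K3 surface. Piyaratne and Toda \cite{PT} treated threefolds satisfying a Bogomolov--Gieseker inequality. Moduli spaces on general projective varieties, where stability conditions exist by \cite{Li}, are the subject of \cite{LLL}. In the relative theory of \cite{BLMNPS}, openness is part of the definition. The most general result we know is that of Halpern-Leistner and Robotis \cite{HR}. They construct moduli spaces under the hypothesis that dimensions of morphism spaces are bounded in terms of mass, and conjecture that this always holds for smooth and proper categories. These arguments use either the construction of the stability condition or a boundedness hypothesis.

We show that openness follows from the axioms alone. As a consequence, every numerical stability condition on a smooth and proper dg-category, in particular on a smooth projective variety, has algebraic moduli stacks. If there are no strictly semistable objects, the moduli space is separated and its irreducible components are proper.

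Two questions remain open. We prove that the stacks are locally of finite type, and we obtain finite type only for Calabi--Yau categories of dimension two. Also, we do not settle generic flatness for noetherian hearts which do not come from a stability condition.

\subsection{A note on conventions}
Throughout, $k$ is an algebraically closed field, of any characteristic unless we say otherwise. A \emph{variety} is an integral separated $k$-scheme of finite type. \emph{Points} and \emph{fibres} are closed points and closed fibres unless a field extension is specified. We fix a small pretriangulated $k$-linear dg-category $\cC$ such that $H^0(\cC)$ is Karoubian. Triangles, t-structures and stability conditions refer to $H^0(\cC)$. Stability conditions always have the support property.

\subsection{Structure of the paper}
In \S\ref{sec:prelim} we recall the category $\cC_S$ of families of objects of $\cC$ over a scheme $S$, and some facts on stability conditions.

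In \S\ref{sec:rank} we study \emph{rank functions}. These are nonnegative real functions on objects which are additive on direct sums and subadditive on triangles. We bound the total amount by which a rank function can jump along a curve by a constant times the degree of the curve. The bound does not involve the genus. Any Zariski dense set meets some curves in many more points than their degree, and this gives the following.

\begin{introtheorem}[cf.\ Theorem \ref{thm:usc}]
Let $\lambda$ be a rank function on $\cC$, let $S$ be a projective scheme and let $E\in\cC_S$. Then $s\mapsto\lambda(E_s)$ is upper semicontinuous in the Zariski topology.
\end{introtheorem}

A stability condition supplies enough rank functions to detect all Harder--Narasimhan phases. This yields our main result.

\begin{introtheorem}[cf.\ Theorem \ref{thm:open}]
Let $(Z,\cP)$ be a stability condition on $\cC$, let $S$ be a scheme of finite type and let $E\in\cC_S$. For every interval $I\subseteq\mathbb R$, the set of points $s$ with $E_s\in\cP(I)$ is open. In particular, being semistable of a given phase and lying in the heart are open conditions.
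\end{introtheorem}

In \S\ref{sec:rings} we combine this with the change of rings of \cite{AP,Po,GLV}. The heart in the next statement need not be noetherian.

\begin{introtheorem}[cf.\ Theorem \ref{thm:generic}]
Let $\cC$ be smooth and proper, and let $\cA$ be the heart of a stability condition. Let $S$ be an affine variety, and suppose that $E\in\cC_S$ lies in the heart of the induced t-structure. Then $E_s\in\cA$ for all $s$ in a dense open subset of $S$.
\end{introtheorem}

Moduli are treated in \S\ref{sec:moduli}.

\begin{introtheorem}[cf.\ Theorems \ref{thm:alg} and \ref{thm:reduction}, Corollary \ref{cor:proper}]
Let $\sigma$ be a numerical stability condition on a smooth and proper dg-category.
\begin{enumerate}
\item The semistable objects of class $v$ and phase $\phi$ form an algebraic stack $\cM_\sigma(v,\phi)$, locally of finite type over $k$.
\item A family of semistable objects over a dense open subset $U$ of a variety $S$ extends to a family of semistable objects after finitely many blow-ups of $S$ with centres outside $U$.
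\item If all objects of $\cM_\sigma(v,\phi)(k)$ are stable, then $\cM_\sigma(v,\phi)$ is a $\mathbb G_m$-gerbe over a separated algebraic space whose irreducible components are proper.
\end{enumerate}
\end{introtheorem}

The last result applies in particular to every connected component of the stability space of a K3 surface.

\begin{introtheorem}[cf.\ Theorem \ref{thm:cy}]
Let $\cC$ be a smooth and proper $2$-Calabi--Yau dg-category in characteristic zero. Let $\sigma$ be a stability condition with respect to the numerical Grothendieck group of $\cC$. Then $\cM_\sigma(v,\phi)$ is of finite type. If it is nonempty and all its objects are stable, then its coarse space is smooth, proper and connected, of dimension $2-\chi(v,v)$.
\end{introtheorem}

\section{Preliminaries on families and stability conditions}\label{sec:prelim}

\subsection{Families of objects}
For a quasi-compact quasi-separated $k$-scheme $S$, let $\cC_S$ be the dg-category of perfect modules over $\cC\otimes_k\Perf(S)$. It is the thick closure of the objects $G\boxtimes F$ with $G\in\cC$ and $F\in\Perf(S)$. If $\cC=\Perf(X)$, then $\cC_S=\Perf(X\times S)$. For $S=\Spec R$ we write $\cC_R$; this is the category of compact objects in the derived category $\sD(\cC\otimes R)$.

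Pullback, tensor product with a perfect complex, and proper perfect pushforward act on these categories through the second factor. They are always derived. We write $E_T$ for the pullback of $E\in\cC_S$ along $T\to S$, so that $E_s\in\cC$ is the fibre at a point $s$. We use the following standard facts.

\begin{itemize}
\item[(F1)] If $S$ is quasi-projective with an ample line bundle $H$, then every $E\in\cC_S$ is a direct summand of an iterated extension of finitely many objects $G_j\boxtimes H^{a_j}$, with $G_j\in\cC$ and $a_j\in\mathbb Z$. Indeed, the powers of $H$ generate $\Perf(S)$.
\item[(F2)] Let $U$ be open in a scheme $S$ of finite type. An object of $\cC_U$ whose class in $K_0(\cC_U)$ vanishes extends to $\cC_S$ \cite{Ne,Th}. This applies to $E\oplus E[j]$ for any $E\in\cC_U$ and any odd $j$.
\item[(F3)] The functor $R\mapsto\cC_R$ commutes with filtered colimits.
\item[(F4)] Let $\cC$ be smooth and proper, with a generator $G_0$. An object $E\in\sD(\cC\otimes R)$ lies in $\cC_R$ if and only if $\RHom(G_0,E)$ is a perfect complex of $R$-modules \cite[\S2]{TV}. For $E,F\in\cC_S$, the relative morphism complex $\RHom_S(E,F)$ is perfect on $S$ and commutes with base change.
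\end{itemize}

\subsection{Stability conditions}
Fix a homomorphism $v\colon K_0(\cC)\to\Lambda$ to a lattice of finite rank. A \emph{stability condition} $\sigma=(Z,\cP)$ consists of a slicing $\cP$ and a homomorphism $Z\colon\Lambda\to\mathbb C$ with the following two properties. We write $Z(E)$ for $Z(v(E))$.
\begin{itemize}
\item For $0\neq E\in\cP(\phi)$ we have $Z(E)\in\mathbb R_{>0}\,e^{i\pi\phi}$.
\item (Support property.) For some norm on $\Lambda_{\mathbb R}$ we have $\|v(E)\|\le|Z(E)|$ for all semistable $E$.
\end{itemize}
If $\cC$ is smooth and proper, $\sigma$ is \emph{numerical} when $v$ factors through the quotient $K_{\mathrm{num}}(\cC)$ of $K_0(\cC)$ by the kernel of the Euler form $\chi$.

Let $E_1,\dots,E_n$ be the Harder--Narasimhan (HN) factors of $E$, of phases $\phi_1>\dots>\phi_n$. We call the $\phi_j$ the \emph{phases of $E$}, and the list of pairs $(\phi_j,v(E_j))$ its \emph{HN type}. The \emph{mass} of $E$ is $m(E)=\sum_j|Z(E_j)|$. For an interval $I$, possibly a single point, $\cP(I)$ consists of the objects with all phases in $I$.

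\begin{lemma}\label{lem:types}
Objects of bounded mass, with phases in a bounded interval, have only finitely many HN types.
\end{lemma}
\begin{proof}
By the support property, the classes of their HN factors lie in a finite subset of $\Lambda\setminus\ker Z$. This bounds the number of factors, and each class determines the phase modulo $2$.
\end{proof}

The next lemma is essentially \cite[Proposition 5.0.1]{AP}.

\begin{lemma}\label{lem:approx}
For $\phi\in\mathbb R$ and $\epsilon>0$, there is a bounded t-structure on $\cC$ with noetherian heart such that
\[
\cP(>\phi+\epsilon)\subseteq\cC^{\le0}\subseteq\cP(>\phi),\qquad
\cP(\le\phi)\subseteq\cC^{\ge1}\subseteq\cP(\le\phi+\epsilon).
\]
\end{lemma}
\begin{proof}
After rotating $\sigma$ we may assume $\phi=-\epsilon/2$. By Bridgeland's deformation theorem \cite{Br,Ba}, the map $\sigma\mapsto Z$ is a local homeomorphism to $\Hom(\Lambda,\mathbb C)$. So there is a stability condition $(Z',\cP')$ with $Z'(\Lambda)\subseteq\mathbb Q[i]$ whose slicing has distance less than $\epsilon/2$ from $\cP$. The t-structure with $\cC^{\le0}=\cP'(>0)$ satisfies the inclusions.

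Let $A_1\subseteq A_2\subseteq\cdots\subseteq A$ be a chain in its heart. Since $Z'(\Lambda)$ is discrete, $\operatorname{Im}Z'(A_n)$ is constant for $n\ge n_0$. The $A_n/A_{n_0}$ are then subobjects in $\cP'(1)$ of the phase $1$ factor of $A/A_{n_0}$. That factor has finite length in $\cP'(1)$, so the chain is stationary.
\end{proof}

\section{Rank functions on dg-categories}\label{sec:rank}

In this section $\cC$ need be neither smooth nor proper.

\subsection{Rank functions from stability conditions}

\begin{definition}
A \emph{rank function} on $\cC$ assigns a real number $\lambda(E)\ge0$ to each object, so that
\begin{enumerate}
\item $\lambda(E\oplus F)=\lambda(E)+\lambda(F)$;
\item $\lambda(F)\le\lambda(E)+\lambda(G)$ for every distinguished triangle $E\to F\to G$.
\end{enumerate}
\end{definition}

This is the notion of Chuang and Lazarev \cite{CL}, except that we do not require invariance under the shift. If $E$ is a direct summand of an iterated extension of $G_1,\dots,G_r$, then $\lambda(E)\le\sum_j\lambda(G_j)$.

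Given a stability condition and $\phi\in\mathbb R$, let $H^0_\phi$ be the cohomology functor with values in the heart $\cP(\phi,\phi+1]$. In terms of the HN factors of $E$, put
\begin{equation}\label{eq:lambda}
\lambda_\phi(E)=\operatorname{Im}\bigl(e^{-i\pi\phi}Z(H^0_\phi E)\bigr)
=\sum_{\phi<\phi_j<\phi+1}|Z(E_j)|\sin\pi(\phi_j-\phi).
\end{equation}

\begin{lemma}\label{lem:rank}
The functions $\lambda_\phi$ and $m$ are rank functions. If $S$ is of finite type and $E\in\cC_S$, then the fibres of $E$ have only finitely many HN types.
\end{lemma}
\begin{proof}
The function $\operatorname{Im}(e^{-i\pi\phi}Z)$ is additive and nonnegative on $\cP(\phi,\phi+1]$. The long exact cohomology sequence therefore shows that $\lambda_\phi$ is a rank function. So is
\[
m=\frac\pi2\int_{\mathbb R}\lambda_\phi\,d\phi .
\]
For the last claim we may assume $S$ affine. By (F1), every fibre is a summand of an iterated extension of the same objects $G_1,\dots,G_r$. This bounds its mass and its phases, and Lemma \ref{lem:types} applies.
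\end{proof}

The triangle inequality for the mass is due to Ikeda \cite{Ik}.

\subsection{Families over curves}
Fix a rank function $\lambda$, and put $c(G)=\max\{\lambda(G[-1]),\lambda(G),\lambda(G[1])\}$. The following inequality is the basis of the paper.

\begin{proposition}\label{prop:bezout}
Let $C$ be a smooth projective connected curve. Let $E\in\cC_C$ be a direct summand of an iterated extension of objects $G_1\boxtimes L_1,\dots,G_r\boxtimes L_r$, where the $L_j$ are line bundles. Let $x_1,\dots,x_n$ be distinct points of $C$, and let $x_0$ be any point. Then
\[
\sum_{i=1}^n\bigl(\lambda(E_{x_i})-\lambda(E_{x_0})\bigr)\le 2\sum_{j=1}^r c(G_j)\,|\deg L_j| .
\]
\end{proposition}
\begin{proof}
Write $\delta=\sum_jc(G_j)|\deg L_j|$, and consider the exact functor
\[
\Phi\colon\Perf(C)\to\cC,\qquad \Phi(F)=\mathbb R\Gamma(C,E\otimes F).
\]
It satisfies $\Phi(\cO_x)=E_x$.

Let $g$ be the genus of $C$. A general line bundle of any given degree has $H^0=0$ or $H^1=0$. Hence there is a dense open subset $\Omega\subseteq\Pic^{g-1}(C)$ such that, for $\theta\in\Omega$ and all $j$, the cohomology of $L_j\otimes\theta$ is concentrated in one of the degrees $0,1$. By Riemann--Roch it has dimension $|\deg L_j|$. The object $\Phi(\theta)$ is a summand of an iterated extension of the objects $G_j\otimes\mathbb R\Gamma(L_j\otimes\theta)$. Thus
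\[
\lambda(\Phi(\theta))\le\delta\quad\text{and}\quad\lambda(\Phi(\theta)[1])\le\delta\qquad\text{for }\theta\in\Omega.
\]

Since $\Pic^{g-1}(C)$ is irreducible, we can choose $\theta\in\Omega$ such that $\theta'=\theta(nx_0-x_1-\dots-x_n)$ also lies in $\Omega$. Put $N=\theta(-x_1-\dots-x_n)$. There are exact sequences
\[
0\to N\to\theta\to\bigoplus_{i=1}^n\cO_{x_i}\to0,\qquad
0\to N\to\theta'\to\cO_{nx_0}\to0 .
\]
They give distinguished triangles
\[
\Phi(\theta)\to\bigoplus_{i=1}^nE_{x_i}\to\Phi(N)[1],\qquad
\Phi(\cO_{nx_0})\to\Phi(N)[1]\to\Phi(\theta')[1].
\]
The object $\Phi(\cO_{nx_0})$ is an iterated extension of $n$ copies of $E_{x_0}$. Therefore
\[
\sum_{i=1}^n\lambda(E_{x_i})\le\delta+\lambda(\Phi(N)[1])\le2\delta+n\lambda(E_{x_0}).\qedhere
\]
\end{proof}

\subsection{Semicontinuity}
We need irreducible curves of small degree through many general points. The count is the familiar one behind the upper bound for multi-point Seshadri constants.

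\begin{lemma}\label{lem:curves}
Let $S$ be a projective variety of dimension $d\ge1$, let $p\colon S\to\mathbb P^d$ be finite and surjective, and let $H=p^*\cO(1)$. For $N\ge1$ put $n=\binom{N+d}{d}-d$. There is a dense open subset of $S^{n+1}$ in which every tuple lies on an integral curve $C\subseteq S$ with $H\cdot C\le (H^d)N^{d-1}$.
\end{lemma}
\begin{proof}
Let $V=H^0(\mathbb P^d,\cO(N))$, so that $\dim V=n+d$. The tuples which impose independent conditions on $V$ form a dense open subset $X\subseteq(\mathbb P^d)^{n+1}$. Sending a tuple to the space of forms vanishing on it defines a morphism $\gamma\colon X\to\operatorname{Gr}(d-1,V)$.

By Bertini's theorems \cite[\S6]{Jo}, there is a dense open subset $O$ of the Grassmannian such that each $V'\in O$ cuts out a smooth complete intersection curve $\Gamma$ with $p^{-1}(\Gamma)$ irreducible. The forms of degree $N$ vanishing on $\Gamma$ are exactly those in $V'$. As $\dim V/V'=n+1$, the curve $\Gamma$ contains $n+1$ points imposing independent conditions on $V$. So $\gamma^{-1}(O)$ is nonempty.

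Its preimage in $S^{n+1}$ is the required open set. A tuple in it lies on $C=p^{-1}(\Gamma)_{\mathrm{red}}$, which is the support of an intersection of $d-1$ members of $|NH|$. This gives the bound on the degree.
\end{proof}

\begin{theorem}\label{thm:usc}
Let $\lambda$ be a rank function on $\cC$, let $S$ be a projective scheme and let $E\in\cC_S$. For each $a\in\mathbb R$, the set $\{s\in S(k):\lambda(E_s)\ge a\}$ is Zariski closed.
\end{theorem}
\begin{proof}
Write $f(s)=\lambda(E_s)$ and $B=\{f\ge a\}$. Replace $S$ by an irreducible component of the closure of $B$, with its reduced structure. Now $S$ is a variety in which $B$ is dense, and we must show $B=S(k)$. We may assume $d=\dim S\ge1$. Suppose that $f(s_0)\le a-2\epsilon$ for some point $s_0$ and some $\epsilon>0$.

Choose $p$ and $H$ as in Lemma \ref{lem:curves}. Choose $G_j$ and $a_j$ as in (F1), and put $c=2\sum_jc(G_j)|a_j|$. Let $C\subseteq S$ be an integral curve. Applying Proposition \ref{prop:bezout} to its normalization gives
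\begin{equation}\label{eq:bezout}
\sum_{i=1}^n\bigl(f(x_i)-f(x_0)\bigr)\le c\,(H\cdot C)
\end{equation}
for all $x_0\in C$ and all distinct $x_1,\dots,x_n\in C$.

The set $A=\{f<a-\epsilon\}$ is dense. Indeed, any nonempty open subset of $S$ meets an integral curve through $s_0$. By \eqref{eq:bezout} with $x_0=s_0$, all but finitely many points of this curve lie in $A$.

Let $N$ and $n$ be as in Lemma \ref{lem:curves}. The set $A\times B^n$ is dense in $S^{n+1}$. So there are distinct points $x_0\in A$ and $x_1,\dots,x_n\in B$ on an integral curve of degree at most $(H^d)N^{d-1}$. By \eqref{eq:bezout},
\[
\Bigl(\tbinom{N+d}{d}-d\Bigr)\epsilon\le c\,(H^d)N^{d-1}.
\]
The left side grows like $N^d$, so this is false for large $N$.
\end{proof}

\subsection{Openness of semistability}

\begin{theorem}\label{thm:open}
Let $(Z,\cP)$ be a stability condition on $\cC$, let $S$ be a scheme of finite type and let $E\in\cC_S$.
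\begin{enumerate}
\item For every $\phi$, the function $s\mapsto\lambda_\phi(E_s)$ is upper semicontinuous on $S(k)$.
\item For every interval $I$, the set $\{s\in S(k):E_s\in\cP(I)\}$ is open.
\end{enumerate}
\end{theorem}
\begin{proof}
We may assume that $S$ is affine, and hence open in a projective scheme $\overline S$. By Lemma \ref{lem:rank}, the fibres of $E$ have finitely many HN types.

(1) Choose an odd $j$ so large that $\lambda_\phi(E_s[j])=0$ for all $s$. By (F2), $E\oplus E[j]$ extends to $\overline S$. Apply Theorem \ref{thm:usc} to this extension.

(2) By \eqref{eq:lambda}, $\lambda_\phi(E_s)$ depends only on the HN type of $E_s$. So it takes finitely many values, and (1) shows that
\[
U_\phi=\{s:\lambda_\phi(E_s)=0\}=\{s:E_s\text{ has no phase in }(\phi,\phi+1)\}
\]
is open. For the same reason there are only finitely many distinct sets $U_\phi$, so any intersection of them is open.

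If no fibre has a phase in $I$, the set in (2) is $\bigcap_\phi U_\phi$. Otherwise, let $a$ and $b$ be the least and the greatest phase in $I$ which occur. The set in (2) is then the intersection of the $U_\phi$ with $\phi\le a-1$ or $\phi\ge b$.
\end{proof}

\section{Change of rings}\label{sec:rings}

From now on $\cC$ is smooth and proper, and $G_0$ is a generator.

\subsection{Coextension of scalars}
Consider a bounded t-structure on $\cC$ with heart $\cA$. It extends to a t-structure on $\sD(\cC)$ whose aisles consist of the filtered colimits of objects of $\cC^{\le0}$ and of $\cC^{\ge0}$. The heart is $\Ind(\cA)$, and truncations commute with filtered colimits; see \cite[Lemma C.2.4.3]{Lu} or \cite{GLSV}.

Let $R$ be a commutative $k$-algebra. Then $\sD(\cC\otimes R)$ is the coextension of scalars of $\sD(\cC)$ along $k\to R$. By \cite[Theorem 1]{GLV} it has a t-structure $(\sD^{\le0},\sD^{\ge0})$ whose aisles are detected in $\sD(\cC)$. Its heart $\cA_R$ is the category of $R$-modules in $\Ind(\cA)$. We call it the \emph{induced t-structure}. It is the one used over affine bases in \cite{AP,Po}.

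If $E\in\sD^{\le0}$ and $N$ is an $R$-module, then
\[
E\lotimes_RN\in\sD^{\le0}\quad\text{and}\quad H^0(E\lotimes_RN)=H^0(E)\otimes_RN .
\]
For $M\in\cA_R$ we write $\Tor_i^R(M,N)=H^{-i}(M\lotimes_RN)$. We call $M$ \emph{flat} if these objects vanish for all $i>0$ and all $N$.

For each $G\in\cC$ there is an integer $a$ such that $\Hom(G,X)=0$ whenever $X\in\sD^{\ge a}$ or $X\in\sD^{\le-a}$. For $X\in\cC$ this follows from Serre duality and the boundedness of the t-structure. It passes to filtered colimits because $G$ is compact. Taking $G=G_0$, we see that the induced t-structure is non-degenerate.

\subsection{Noetherian hearts}
The facts in the next lemma are known in various forms \cite{AP,Po,AZ,BLMNPS}. We include a proof in our setting.

\begin{lemma}\label{lem:noeth}
Assume that $\cA$ is noetherian and that $R$ is of finite type over $k$.
\begin{enumerate}
\item If $E\in\cC_R$ and $N$ is a finite $R$-module, then $E\lotimes_RN$ is bounded and has noetherian cohomology objects.
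\item If $M\in\cA_R$ is noetherian and $G\in\cC$, then $\bigoplus_i\Hom(G,M[i])$ is a finite $R$-module. If moreover $R$ is smooth, then $M\in\cC_R$.
\item If $M\in\cA_R$ is noetherian and $M=\mathfrak mM$ for all maximal ideals $\mathfrak m$, then $M=0$.
\item If all fibres of $E\in\cC_R$ lie in $\cC^{\le0}$, then $E\lotimes_RN\in\sD^{\le0}$ for every $R$-module $N$. The same holds with $\ge0$ in place of $\le0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) For $A\in\cA$, the object $A\otimes_kR$ is noetherian by the Hilbert basis theorem for abelian categories \cite[\S B5]{AZ}. So is $A\otimes_kN$. The claim follows, since the objects $A\otimes_kR$ generate $\cC_R$ as a thick subcategory.

(2) There is an exact sequence $0\to M'\to A\otimes_kR\to M\to0$ with $A\in\cA$ and $M'$ noetherian. It gives exact sequences
\[
\Hom(G,A[i])\otimes_kR\to\Hom(G,M[i])\to\Hom(G,M'[i+1]).
\]
These groups vanish for $|i|\gg0$, uniformly in $M$. Descending induction on $i$, for all $M$ at once, proves finiteness. The second claim follows from (F4).

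(3) Otherwise $M$ has a simple quotient $Q$, which is a quotient of some $A\otimes_kR$. The division ring $\End(Q)$ embeds in $\Hom(A,Q)$, so it is a finite $R$-module by (2). The image of $R$ in it is therefore a field. Thus a maximal ideal $\mathfrak m$ kills $Q$, which contradicts $M=\mathfrak mM$.

(4) Suppose that the fibres lie in $\cC^{\le0}$. If $E\in\sD^{\le i}$ with $i>0$, then $H^i(E)/\mathfrak mH^i(E)=0$ for all $\mathfrak m$, so $H^i(E)=0$ by (1) and (3). Hence $E\in\sD^{\le0}$, and the claim follows.

Suppose that the fibres lie in $\cC^{\ge0}$. By filtered colimits and noetherian induction, it suffices to treat $N=R/\mathfrak p$ for a prime $\mathfrak p$, assuming the claim for finite modules with smaller support. If $\mathfrak p$ is maximal, this is the hypothesis. Otherwise every maximal ideal contains some $f\notin\mathfrak p$. Since $E\lotimes_R(N/fN)\in\sD^{\ge0}$, the element $f$ acts surjectively on $H^i(E\lotimes_RN)$ for $i<0$. These objects vanish by (1) and (3).
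\end{proof}

In particular, a family whose fibres all lie in $\cA$ is a flat object of $\cA_R$.

\subsection{Generic flatness}
Fix a stability condition $\sigma=(Z,\cP)$. We write $\sD_{>\phi}$ and $\sD_{\le\phi}$ for the two aisles of $\sD(\cC\otimes R)$ induced by $\cP(>\phi)$ and $\cP(\le\phi)$.

\begin{lemma}\label{lem:fibrewise}
Let $R$ be of finite type, let $E\in\cC_R$ and let $N$ be an $R$-module. If all fibres of $E$ lie in $\cP(>\phi)$, then $E\lotimes_RN\in\sD_{>\phi}$. If they all lie in $\cP(\le\phi)$, then $E\lotimes_RN\in\sD_{\le\phi}$.
\end{lemma}
\begin{proof}
In the first case, Lemma \ref{lem:rank} shows that the fibres lie in $\cP(>\phi+\epsilon)$ for some $\epsilon>0$. Apply Lemma \ref{lem:noeth}(4) to the t-structure of Lemma \ref{lem:approx}.

In the second case, the same two lemmas show that $E\lotimes_RN$ is right orthogonal to $\cP(>\phi+\epsilon)$ in $\sD(\cC)$, for every $\epsilon>0$. So it is right orthogonal to $\cP(>\phi)$, which is the claim.
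\end{proof}

\begin{theorem}\label{thm:generic}
Let $S$ be a variety, let $E\in\cC_S$ and let $\phi\in\mathbb R$. There are a dense affine open subset $U\subseteq S$ and a distinguished triangle
\[
E'\to E_U\to E''
\]
in $\cC_U$ such that $E'_s\in\cP(>\phi)$ and $E''_s\in\cP(\le\phi)$ for all $s\in U(k)$. This is the truncation triangle of $E_U$ for the induced t-structure.

In particular, if $S$ is affine and $E$ lies in the heart induced by $\cP(\phi,\phi+1]$, then $E_s\in\cP(\phi,\phi+1]$ for all $s$ in a dense open subset.
\end{theorem}
\begin{proof}
Shrinking $S$, we may assume that $S=\Spec R$ has an \'etale morphism $(x_1,\dots,x_d)\colon S\to\mathbb A^d$. Choose $\epsilon>0$ such that no fibre of $E$ has a phase in $(\phi,\phi+\epsilon]$, and take the noetherian t-structure of Lemma \ref{lem:approx}. By Lemma \ref{lem:noeth}(1) and (2), the objects $E'=\tau^{\le0}E$ and $E''=\tau^{\ge1}E$ lie in $\cC_R$. All fibres of $E'$ lie in $\cC^{\le0}$.

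We first find one point $s$ with $E''_s\in\cC^{\ge1}$, as in \cite[\S3.5]{AP}. Let $F\in\cC_R\cap\sD^{\ge1}$ and $x\in R$. The kernels of $x-c$ on $H^1(F)$, for $c\in k$, form a direct sum. As $H^1(F)$ is noetherian, all but finitely many of them vanish. For such $c$, the cone of $x-c$ on $F$ lies again in $\cC_R\cap\sD^{\ge1}$.

Start from $E''$ and apply this to $x_1,\dots,x_d$ in turn. Only finitely many values are excluded at each step, so we can choose $(c_1,\dots,c_d)$ in the image of $S$, which is open. The iterated cone is the direct sum of the fibres $E''_s$ over this point. These fibres therefore lie in $\cC^{\ge1}$.

At such a point $s$, the triangle $E'_s\to E_s\to E''_s$ is the truncation triangle for the noetherian t-structure. By the choice of $\epsilon$, it is also the truncation of the HN filtration at $\phi$. So $E'_s\in\cP(>\phi)$ and $E''_s\in\cP(\le\phi)$. By Theorem \ref{thm:open}, both conditions hold on an affine neighbourhood $U$ of $s$. Lemma \ref{lem:fibrewise} identifies the triangle over $U$ with the truncation triangle for $(\sD_{>\phi},\sD_{\le\phi})$.

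For the last statement, apply this at $\phi$ and at $\phi+1$.
\end{proof}

We can now treat points which are not closed. For a field extension $K/k$, let $\cP_K(I)$ consist of the objects of $\cC_K$ isomorphic to some $E\lotimes_RK$, where $R\subseteq K$ is a finitely generated subalgebra and all fibres of $E\in\cC_R$ lie in $\cP(I)$.

\begin{corollary}\label{cor:fields}
The categories $\cP_K(\phi)$ form a slicing of $\cC_K$, with
\[
\cP_K(>\phi)=\cC_K\cap\sD_{>\phi},\qquad\cP_K(\le\phi)=\cC_K\cap\sD_{\le\phi}.
\]
Let $S$ be of finite type, let $E\in\cC_S$ and let $t\in S(K)$. Then $E_t\in\cP_K(I)$ if and only if $t$ lands in the open subscheme given by Theorem \ref{thm:open}(2).
\end{corollary}
\begin{proof}
By (F3), any finite diagram in $\cC_K$ is defined over some finitely generated $R\subseteq K$. If $E,F\in\cC_R$ have fibres in $\cP(>\phi)$ and $\cP(\le\phi)$, then the fibres of $\RHom_R(E,F)$ lie in positive degrees. This perfect complex therefore has Tor-amplitude in positive degrees, which gives the vanishing of morphisms required of a slicing. HN filtrations are obtained by applying Theorem \ref{thm:generic} at the finitely many phases of the fibres. Lemma \ref{lem:fibrewise} with $N=K$ gives the inclusions $\subseteq$ in the two formulas. Equality follows from the uniqueness of truncation triangles.

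If $t$ lands in the open subscheme, then $E_t\in\cP_K(I)$ by definition. Conversely, suppose that $E_t\cong F\lotimes_RK$, where all fibres of $F$ lie in $\cP(I)$. After enlarging $R$, both $t$ and the isomorphism are defined over $R$. Then all closed points of $\Spec R$ map to the open subscheme, and hence all its points do.
\end{proof}

So $\cP_K$ is the usual base change of the slicing, defined by the induced t-structures.

\section{Moduli of semistable objects}\label{sec:moduli}

\subsection{Recollections}\label{ssec:tv}
In this section $\cC$ is smooth and proper and $\sigma$ is numerical. The class $v(E_s)$ is then locally constant in families, because the numbers $\chi(G,E_s)$ are. In particular, the class of an object of $\cC_K$ is well defined.

We use the following results of To\"en and Vaqui\'e \cite[\S3]{TV}, restricted to ordinary schemes. The functor $\cM_\cC$ which sends $T$ to the space of objects of $\cC_T$ is a union of open higher Artin stacks, locally of finite presentation over $k$. For a function $\nu\colon\mathbb Z\to\mathbb N$ with finite support, the inequalities $\dim\Hom(G_0,E[i])\le\nu(i)$ define a quasi-compact open substack. The objects with $\Ext^{<0}(E,E)=0$ form an open substack, which is an algebraic stack in the usual sense. Those which also have $\End(E)=k$ are called \emph{simple}. They form an open substack which is a $\mathbb G_m$-gerbe over an algebraic space $M^{\mathrm{sp}}$. All of this applies as well to the dg-category $\operatorname{Mor}(\cC)$ of morphisms in $\cC$, which is again smooth and proper.

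\subsection{Statement of the main results}
Let $\cM_\sigma(v,\phi)$ be the functor of families $E\in\cC_T$ such that $E_t$ lies in $\cP_K(\phi)$ and has class $v$, for every field $K$ and every $t\in T(K)$.

\begin{theorem}\label{thm:alg}
The functor $\cM_\sigma(v,\phi)$ is an algebraic stack, locally of finite type over $k$, and it is open in $\cM_\cC$. The same holds for the stack of objects in the heart $\cP(\phi,\phi+1]$.
\end{theorem}
\begin{proof}
By (F3), a family over an affine scheme is pulled back from a scheme of finite type. By Corollary \ref{cor:fields}, the condition $E_t\in\cP_K(I)$ therefore defines an open substack of $\cM_\cC$ for every interval $I$. Objects of a heart have no negative self-extensions, so \S\ref{ssec:tv} applies.
\end{proof}

\begin{theorem}\label{thm:reduction}
Let $U$ be a dense open subset of a variety $S$, and let $E\in\cC_U$ have all its fibres in $\cP(\phi)$. There is a finite composition of blow-ups $S'\to S$, with centres outside $U$, such that $E$ extends to an object of $\cC_{S'}$ with all its fibres in $\cP(\phi)$.
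\end{theorem}

Over smooth curves, this is the valuative criterion of \cite{AP}. The proof occupies \S\ref{ssec:stratum} and \S\ref{ssec:langton}. We first draw the consequences for moduli.

\begin{corollary}\label{cor:proper}
\begin{enumerate}
\item Let $V\supseteq k$ be any valuation ring, with fraction field $K$. Every $K$-point of $\cM_\sigma(v,\phi)$ extends to a $V$-point.
\item Suppose that all objects of $\cM_\sigma(v,\phi)(k)$ are stable. Then $\cM_\sigma(v,\phi)$ is a $\mathbb G_m$-gerbe over a separated algebraic space $M$, locally of finite type, whose irreducible components are proper.
\end{enumerate}
\end{corollary}
\begin{proof}
(1) The point comes from a family over $U=\Spec R$, with $R\subseteq K$ finitely generated. Apply Theorem \ref{thm:reduction} to a projective closure $S$ of $U$. Since $S'$ is proper, $\Spec K\to U$ extends to $\Spec V\to S'$.

(2) Stable objects are simple, so $M$ exists as an open subspace of $M^{\mathrm{sp}}$. Let $E$ and $F$ be two families over a scheme $T$ of finite type. The complex $\RHom_T(E,F)$ has Tor-amplitude in degrees $\ge0$. So there is a coherent sheaf $Q$ which represents $N\mapsto\Hom(E,F\otimes N)$, compatibly with base change. A nonzero map between stable objects of the same phase is invertible. Hence $T\times_{M\times M}M$ is the scheme $\mathbb P(Q)$ of invertible quotients of $Q$, which is proper over $T$. Thus $M$ is separated.

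Let $M_0$ be an irreducible component. Choose a family over an affine variety $U$ whose image in $M_0$ is dense. Theorem \ref{thm:reduction} extends it to a projective variety $S'$. As $M$ is separated, the image of $S'$ is closed, so it equals $M_0$. Therefore $M_0$ is proper.
\end{proof}

\subsection{The extremal stratum}\label{ssec:stratum}
Let $S$ be a variety, and let $F\in\cC_S$ have a nonzero fibre. Let $\psi$ be the least phase of any fibre of $F$. For each point $s$ there is a triangle
\[
A_s\to F_s\to B_s,\qquad A_s\in\cP(>\psi),\quad B_s\in\cP(\psi),
\]
where $B_s$ may be zero. Let $b>0$ be the maximum of the masses $m(B_s)$. We call $(\psi,b)$ the \emph{extremal type} of $F$.

Choose $0<\epsilon<1$ such that no fibre has a phase in $(\psi,\psi+\epsilon]$. By Lemma \ref{lem:approx}, there is a t-structure with noetherian heart $\cA$ such that
\[
\cP(>\psi+\epsilon)\subseteq\cC^{\le-1}\subseteq\cP(>\psi).
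\]
We use it throughout. It satisfies $\cP(\psi)\subseteq\cA\subseteq\cP(\psi-1,\psi+\epsilon]$. Moreover $F_s\in\cC^{\le0}$, $A_s\in\cC^{\le-1}$ and $H^0(F_s)=B_s$.

\begin{lemma}\label{lem:sub}
Let $B\in\cP(\psi)$, and let $K\subseteq B$ be a nonzero subobject in $\cA$. Then $e^{-i\pi\psi}Z(K)\notin\mathbb R_{\le0}$.
\end{lemma}
\begin{proof}
The triangle $(B/K)[-1]\to K\to B$ shows that $K\in\cP(\le\psi)$. Hence $K\in\cP(\psi-1,\psi]$.
\end{proof}

For an $S$-scheme $T$, let $Y(T)$ be the space of triangles $A\to F_T\to B$ in $\cC_T$ such that, at all field-valued points, $A$ has phases $>\psi$ and $B$ is semistable of phase $\psi$ and mass $b$.

\begin{proposition}\label{prop:stratum}
The functor $Y$ is represented by a closed subscheme of $S$, with $Y(k)=\{s:m(B_s)=b\}$.
\end{proposition}
\begin{proof}
The description of $Y(k)$ is clear. This set is closed by Theorem \ref{thm:open}(1), because $\lambda_{\psi-1+\epsilon}(F_s)=m(B_s)\sin\pi\epsilon$.

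Given two triangles in $Y(T)$, the complex $\RHom_T(A,B')$ has Tor-amplitude in positive degrees. So $Y(T)$ is empty or contractible, and $Y\to S$ is a monomorphism. By Corollary \ref{cor:fields}, $Y$ is open in $S\times_{\cM_\cC}\cM_{\operatorname{Mor}(\cC)}$. It is therefore an algebraic space locally of finite type. Being separated and locally quasi-finite over $S$, it is a scheme.

By Theorem \ref{thm:generic} and noetherian induction, the set $Y(k)$ is covered by finitely many subvarieties of $S$ which lift to $Y$. Hence $Y$ is quasi-compact.

Next, let $C=\Spec R$ be a smooth connected curve, and let $C\to S$ map $C(k)$ into $Y(k)$. We claim that this morphism lifts to $Y$. By Lemma \ref{lem:noeth}, we have $F_C\in\sD^{\le0}$, and $M=H^0(F_C)$ is noetherian and lies in $\cC_R$. Let $x$ be a point with maximal ideal $\mathfrak m$. Then
\[
H^0(M_x)=M/\mathfrak mM=B_x,\qquad H^{-1}(M_x)=\Tor_1^R(M,k(x)).
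\]
The second object is isomorphic to the part of $M$ killed by $\mathfrak m$. It vanishes for all but finitely many $x$, since $M$ is noetherian. Both $Z(M_x)$ and $Z(B_x)=be^{i\pi\psi}$ are independent of $x$. Therefore $Z(H^{-1}(M_x))=0$ for all $x$.

Let $L\subseteq M$ be the $\mathfrak m$-power torsion. It is killed by a power of $\mathfrak m$, and its underlying object lies in $\cA$. The kernel and cokernel of a uniformizer on $L$ have the same class, so $Z(L/\mathfrak mL)=0$. On the other hand, $L/\mathfrak mL$ embeds in $M/\mathfrak mM=B_x$. By Lemma \ref{lem:sub} it vanishes, so $L=0$. Thus $M_x=B_x$ for all $x$, and the map $F_C\to M$ defines the lift.

By Zariski's main theorem, $Y$ is dense and open in a scheme $\overline Y$ finite over $S$. Suppose that $\overline Y\setminus Y$ contains a point. Choose a smooth connected affine curve $C\to\overline Y$ which passes through it and meets $Y$. The composite $C\to S$ lands in the closed set $Y(k)$, so it lifts to $Y$. This gives two distinct maps $C\to\overline Y$ which agree on a dense open subset, contradicting separatedness. Hence $Y\to S$ is a finite monomorphism, that is, a closed immersion.
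\end{proof}

\subsection{The proof of Theorem \ref{thm:reduction}}\label{ssec:langton}
We improve the extremal type by Langton's elementary modification \cite{La}, performed after a blow-up in the manner of \cite{RG}. It is essential to use the full scheme structure of $Y$, as is done over discrete valuation rings in \cite[\S6]{AHH}.

Keep the notation of \S\ref{ssec:stratum}, and assume $Y\ne S$. Let $p\colon S_1\to S$ be the blow-up of $Y$, and let $i\colon D\to S_1$ be the exceptional Cartier divisor. Since $D$ maps to $Y$, we have a triangle $A\to F_D\to B$ in $\cC_D$. Define $F_1\in\cC_{S_1}$ by the triangle
\[
F_1\to p^*F\to i_*B .
\]

\begin{proposition}\label{prop:step}
For every point $y$ of $S_1$, the fibre $(F_1)_y$ has mass at most $m(F_{p(y)})$. Its phases lie between the least and the greatest phase of $F_{p(y)}$. Its HN factor of phase $\psi$, which may be zero, has mass strictly less than $b$.
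\end{proposition}
\begin{proof}
This is clear for $y\notin D$, so let $y\in D$. The triangle $B(-D)[1]\to i^*i_*B\to B$ and the octahedral axiom give a triangle
\[
B_y\to(F_1)_y\to A_y .
\]
This proves the first two claims. We may decrease $\epsilon$ so that no fibre of $F_1$ has a phase in $(\psi,\psi+\epsilon]$ either.

Let $\Spec R$ be an affine neighbourhood of $y$ on which $D$ has an equation $t$. Let $\mathfrak m$ be the ideal of $y$, and put $M=H^0(F_R)\in\cA_R$. By Lemma \ref{lem:noeth}(4), we have $F_R\in\sD^{\le0}$ and $A\in\sD^{\le-1}$, and $B$ is a flat object of $\cA_{R/t}$. Hence $B=M/tM$. It follows that $F_1\in\sD^{\le0}$ and $H^0(F_1)=tM$. The phase $\psi$ factor of $(F_1)_y$ is therefore $tM/t\mathfrak mM$. Multiplication by $t$ gives an exact sequence in $\cA$
\[
0\to K\to B_y=M/\mathfrak mM\xrightarrow{\ t\ }tM/t\mathfrak mM\to0 .
\]
If the last term has mass at least $b$, then $e^{-i\pi\psi}Z(K)\in\mathbb R_{\le0}$, and $K=0$ by Lemma \ref{lem:sub}. It remains to rule out $K=0$.

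Suppose that $K=0$. Put $R'=R/t\mathfrak m$ and $B'=M/t\mathfrak mM$. The kernel of $R'\to R/t$ is a square-zero ideal isomorphic to $k$, and
\[
\Tor_1^{R'}(B',R/t)=K=0,\qquad B'\otimes_{R'}R/t=B .
\]
For an $R/t$-module $N$ we have $B'\lotimes_{R'}N=(B'\lotimes_{R'}R/t)\lotimes_{R/t}N$. Since $B$ is flat, this gives $\Tor_1^{R'}(B',N)=0$. Every $R'$-module is an extension of two $R/t$-modules, so $\Tor_1^{R'}(B',-)=0$. By dimension shifting, $B'$ is flat. In particular $B'\lotimes_{R'}R/t=B$.

Perfectness of a complex can be tested modulo a nilpotent ideal, so $B'\in\cC_{R'}$ by (F4). The map $F_{R'}\to H^0(F_{R'})=B'$ restricts to $F_{R/t}\to B$. It therefore defines a point of $Y(R')$, and so $\Spec R'\to S$ factors through $Y$. But the ideal of $Y$ generates $(t)$ in $R$, and $t\notin t\mathfrak m$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:reduction}]
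We may assume that the fibres of $E$ are nonzero. They have a common mass $b_0$. By (F2), $E\oplus E[1]$ extends to some $F\in\cC_S$. At points of $U$, the last HN factor of $F_s$ is $E_s$.

Suppose that the extremal type of $F$ is not $(\phi,b_0)$. Then $Y$ is disjoint from $U$, and we replace $(S,F)$ by $(S_1,F_1)$. Nothing changes over $U$. By Proposition \ref{prop:step}, either $\psi$ increases, or $\psi$ is unchanged and $b$ decreases. The masses and phases of all fibres stay within their initial bounds, so only finitely many extremal types can occur by Lemma \ref{lem:types}.

After finitely many steps we thus reach a variety $S'$ on which the extremal type is $(\phi,b_0)$. The closed subscheme $Y$ then contains the dense open set $U$, so $Y=S'$. The universal object $B$ on $Y$ is the required extension of $E$.
\end{proof}

\subsection{Calabi--Yau categories of dimension two}
Assume now that $k$ has characteristic zero and that the Serre functor of $\cC$ is isomorphic to $[2]$ as a quasi-functor. Assume also that $\Lambda=K_{\mathrm{num}}(\cC)$, with $v$ the quotient map.

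We adapt Mukai's irreducibility argument \cite{Mu}, in the form given to it by Kaledin, Lehn and Sorger \cite[\S4]{KLS}. That argument needs a complete family to start from, and Theorem \ref{thm:reduction} provides one.

\begin{theorem}\label{thm:cy}
The stack $\cM_\sigma(v,\phi)$ is of finite type. If it is nonempty and all its objects are stable, then its coarse space is smooth, proper and connected, of dimension $2-\chi(v,v)$.
\end{theorem}
\begin{proof}
Let $F$ be stable of class $v$ and phase $\phi$. Put $r=-\chi(v,v)$ and $d=r+2=\dim\Ext^1(F,F)$. We claim that \emph{all stable objects of class $v$ and phase $\phi$ are fibres of a single family over a projective variety.}

A nonzero map between $F$ and a semistable object of class $v$ and phase $\phi$, in either direction, is an isomorphism. By Serre duality, such an object is either isomorphic to $F$, or has only $\Ext^1$ with $F$, of dimension $r$. If $d=0$, then $r<0$ and the claim follows. So assume $d\ge1$.

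\emph{Step 1: a complete family.} For a family $\mathcal F$ of simple objects over $T$, the minimal model of $\RHom_T(\mathcal F,\mathcal F)$ at a point has the form $\cO\to\cO^d\to\cO$. The first differential vanishes because of the identity map, and the second by Serre duality. So the cotangent sheaf of $M^{\mathrm{sp}}$ is locally free of rank $d$ on the part of class $v$. In characteristic zero, this part is therefore smooth of dimension $d$.

By Theorem \ref{thm:open}, there is a connected affine \'etale neighbourhood $U$ of $[F]$ which carries a universal family $\mathcal F$ of semistable objects. We may assume that $F$ occurs at exactly one point $u\in U$. Near $u$, the complex $\RHom_U(F,\mathcal F)$ has a minimal model
\begin{equation}\label{eq:monad}
\cO\xrightarrow{\ \alpha\ }\cO^d\xrightarrow{\ \beta\ }\cO .
\end{equation}
The linear parts of $\alpha$ and $\beta$ are given by composition with $T_uU=\Ext^1(F,F)$. So the entries of $\alpha$ generate the maximal ideal of $u$, and by Serre duality so do those of $\beta$.

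By Theorem \ref{thm:reduction}, $\mathcal F$ extends to a semistable family over a projective compactification of $U$. The points with fibre $F$ form a closed subscheme, the preimage of $[F]\in M^{\mathrm{sp}}$. Blow it up and resolve singularities. We obtain a smooth projective variety $S$ with a semistable family $\cE$, in which the preimage of $[F]$ is a Cartier divisor $D$. We have $\cE_D\cong F\boxtimes N$ for a line bundle $N$ on $D$.

The line bundle $\cO_D(-D)$ is generated by the $d$ coordinates at $[F]$. One connected component of $D$ is the exceptional divisor $\mathbb P^{d-1}$ over $u$. Hence
\begin{equation}\label{eq:Dd}
(-D)^{d-1}\cdot D\ge1 .
\end{equation}

\emph{Step 2: a Chern class.} Put $W=\RHom_S(F,\cE)[1]$. Outside $D$ this is a vector bundle of rank $r$, so $r\ge0$. Near $D$, the complex $W[-1]$ is \'etale locally a pullback of \eqref{eq:monad}. There $\alpha$ and $\beta$ are products of an equation of $D$ with nowhere vanishing maps. It follows that $H^{-1}(W)=0$ and $H^1(W)=N$, and that $H^0(W)$ is an extension of a vector bundle $V$ of rank $r$ by $N(D)$. Thus
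\[
[W]=[V]+[N(D)]-[N]\quad\text{in }K_0(S).
\]

Choose $G\in\cC$ with $\chi(G,F)\ne0$. The determinant of $\RHom_S(G,\cE)$ restricts to a nonzero power of $N$. With rational coefficients we may therefore compute as if $N$ were defined on $S$, with first Chern class $n$. The class $[N(D)]-[N]$ then has total Chern class
\[
\frac{(1+n+D)(1+n-D)}{(1+n)^2}=1-\frac{D^2}{(1+n)^2}.
\]
Moreover $[W|_D]=r[N]$, so $D\cdot c(W)=D\cdot(1+n)^r$. We obtain
\[
c(V)=c(W)+\sum_{j\ge1}D^{2j}(1+n)^{r-2j}.
\]
Let $e$ be the even number among $r+1$ and $r+2$. The terms with $2j<e$ have degree at most $r$, and $c_e(V)=0$. Hence $c_e(W)=-D^e$. By \eqref{eq:Dd}, this gives $c_e(W)\cdot D^{d-e}\neq0$.

\emph{Step 3: the claim.} Suppose that a stable object $F'$ of class $v$ and phase $\phi$ is not a fibre of $\cE$. Then $W'=\RHom_S(F',\cE)[1]$ is a vector bundle of rank $r$, so $c_e(W')=0$. Since $F$ and $F'$ are numerically equivalent, for all $Q\in\Perf(S)$ we have
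\[
\chi(W\otimes Q)=-\chi\bigl(F,\mathbb R\Gamma(\cE\otimes Q)\bigr)=\chi(W'\otimes Q).
\]
By Riemann--Roch, the Chern characters of $W$ and $W'$ are numerically equivalent. So are their Chern classes, which contradicts Step 2. This proves the claim.

\emph{Step 4: conclusion.} By the support property, a semistable object of class $v$ and phase $\phi$ is an iterated extension of boundedly many stable objects of phase $\phi$, whose classes lie in a finite set. Applying the claim to these classes, we find a single function $\nu$ with finite support such that $\dim\Hom(G_0,E[i])\le\nu(i)$ for all $E\in\cM_\sigma(v,\phi)(k)$. By \S\ref{ssec:tv}, the stack is of finite type.

If all its objects are stable, then its coarse space is smooth of dimension $d$ by Step 1, or a single reduced point if $d=0$. It is separated by Corollary \ref{cor:proper}. By the claim it is the image of a projective variety, so it is proper and connected.
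\end{proof}

\end{document}
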